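# The $1/N$ expansion of the three-dimensional $O(N)$ linear $\sigma$-model at its critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $O(N)$ linear $\sigma$-model on $\mathbb Z^3$, in infinite volume and at arbitrary coupling. We prove that its critical point has an asymptotic expansion to all orders in $1/N$: a mass gap and long range order hold on the two sides of a window narrower than any power of $1/N$. At the critical point, every $O(N)$ invariant correlation function has an asymptotic expansion to all orders. For the smeared two-point function the expansion is uniform on all length scales up to any power of $N$, and it exhibits the anomalous dimension $\eta=8/(3\pi^2N)$. The proof combines a renormalized flow equation with an energy estimate derived from Dyson–Schwinger equations.

## 1. Introduction

On a three-dimensional discrete torus $\Lambda$, the $O(N)$ linear $\sigma$-model is the probability measure
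$$
d\mu_\Lambda\propto\exp\Big(-\frac12\sum_x\Phi(x)\cdot A\Phi(x)-\frac{\lambda N}{4}\sum_x\big(Q(x,x)-\rho\big)^2\Big)d\Phi,\qquad Q(x,y)=\frac{\Phi(x)\cdot\Phi(y)}N, \tag{1.1}
$$
on fields $\Phi:\Lambda\to\mathbb R^N$. Here $A=-\Delta$ has symbol $A(p)=\sum_i2(1-\cos p_i)$. We fix any $\lambda>0$ and let $\rho$, which acts as an inverse temperature, vary in $[0,1]$.

A *state* is a weak limit point of $\mu_\Lambda$ along cubic tori of side $2^n$. Thus the volume is sent to infinity before $N$. By the infrared bound [FSS], the function $G(x)=\mathbf EQ(0,x)$ satisfies in every state
$$
G(x)=M^2+\int e^{ip\cdot x}\widehat G(p)\,dp,\qquad 0\le\widehat G\le 1/A, \tag{1.2}
$$
where $dp$ is normalized Lebesgue measure on $[-\pi,\pi]^3$. Long range order means $M>0$. We write $C=A^{-1}$ for the Green's function on $\mathbb Z^3$.

Shen, Zhu and Zhu [SZZ] identified the large $N$ fluctuations of invariant observables, and proved a $1/N$ expansion, for the continuum model on the two-dimensional torus at large mass. As they point out, physicists value this expansion as a tool near critical points, where expansions in the coupling fail. Its best known prediction is that $G(x)$ decays at criticality like $|x|^{-1-\eta}$, with $\eta=8/(3\pi^2N)+O(N^{-2})$; see [Ma, MZ].

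The closest rigorous result is Kupiainen's [K]. He proved that the expansion for the fixed length spin model is asymptotic strictly above the critical temperature of the spherical model. The leading order is understood at other temperatures as well [Sh, AK, JHL], and in several continuum settings [SSZZ, SZZ3, DS]. The large $N$ fixed point was constructed in a hierarchical approximation in [GK]. To our knowledge, no correction term has been justified at the critical point of a non-hierarchical short range model, and no expansion of the critical point itself has been proved.

Our first theorem locates the phase transition to all orders. Set
$$
\Pi(p)=\int\frac{dq}{A(q)A(p-q)},\qquad D=\frac1{\lambda^{-1}+\Pi},\qquad \Sigma(p)=2\int D(q)\Big(\frac1{A(q+p)}-\frac1{A(q)}\Big)dq .
$$

**Theorem 1.1.** *There are numbers $\rho_0,\rho_1,\dots$, depending only on $\lambda$, with*
$$
\rho_0=C(0),\qquad \rho_1=\frac2\lambda\int\frac DA\,dp-\int\frac{\Sigma}{A^2}\,dp,
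$$
*and the following property. Put $\rho^{(K)}=\sum_{j\le K}\rho_jN^{-j}$. For every $K\ge1$ there are $N_0,c>0$ such that, for $N\ge N_0$ and in every state:*

1. *If $\rho\le\rho^{(K)}-N^{-K}$, there is a mass gap. For bounded local observables $F,F'$ supported in $\{x_3\le0\}$ and $\{x_3\ge n\}$,*
$$|\mathrm{Cov}(F,F')|\le\|F\|_\infty\|F'\|_\infty\exp\big(-cn(\rho^{(K)}-\rho)/N\big).$$
2. *If $\rho\ge\rho^{(K)}+N^{-K}$, then $M^2\ge\frac12(\rho-\rho^{(K)})$.*

We call a sequence $\rho=\rho(N)$ *critical* if $\rho(N)-\rho^{(K)}=O(N^{-K})$ for all $K$. By Theorem 1.1 the critical points of the model form such a sequence, whether they are defined by the loss of the mass gap, the divergence of the susceptibility, or the onset of long range order.

**Theorem 1.2.** *Let $\rho(N)$ be critical and take any sequence of states.*

1. *For every polynomial $O$ in finitely many variables $Q(x,y)$ there are numbers $O_j$, depending only on $O$ and $\lambda$, such that for all $K$*
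$$\mathbf E\,O=\sum_{j\le K}O_jN^{-j}+O(N^{-K-1}).$$
2. *The field $N^{-1/2}(|\Phi(x)|^2-N\rho_0)$ converges, with all its moments, to the centered stationary Gaussian field with spectral density $2\Pi/(1+\lambda\Pi)$.*

These are the critical, infinite volume counterparts of Theorems 1.2 and 1.1(1) of [SZZ]. To describe long distances, let
$$
\mathcal G(R)=(e^{-2R^2A}G)(0),\qquad \mathcal C(R)=(e^{-2R^2A}C)(0)\asymp R^{-1}.
$$

**Theorem 1.3.** *In the setting of Theorem 1.2 there are functions $g_j$, independent of $N$, such that for all $K$ and $\varepsilon>0$, uniformly in $1\le R\le N^K$,*
$$
\frac{\mathcal G(R)}{\mathcal C(R)}=1+\sum_{j=1}^Kg_j(R)N^{-j}+O(R^\varepsilon N^{-K-1}),\qquad g_j(R)=O(R^\varepsilon).
$$
*Moreover $g_1(R)=-\frac8{3\pi^2}\log R+O(1)$. Hence in this range*
$$
\mathcal G(R)=\mathcal C(R)\,R^{-8/(3\pi^2N)}\big(1+O(1/N)\big).
$$

Since $M^2\le\mathcal G(R)$, the magnetization at criticality is smaller than any power of $1/N$. All these statements are asymptotic in $N$. We do not prove that the window in Theorem 1.1 is a single point, and we do not take $R\to\infty$ at fixed $N$.

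The difficulty is that higher accuracy requires control of longer scales, while the expansion around a massive free field breaks down at a fixed power of $N$. We therefore proceed scale by scale.

First, we solve Polchinski's equation [P] as a formal series in $1/N$ and in the deviation of $Q$ from its Gaussian value. In these variables a single contraction estimate gives the power counting. It leaves one relevant direction, and tuning that direction defines the $\rho_j$.

Next, we compare the truncated series with the true effective potential. This needs $Q$ to be near its Gaussian value at each scale, although the larger scales are not yet controlled. We prove that by an energy estimate for the effective Dyson–Schwinger equation. The energy is scale invariant, so we use a superharmonic weight to gain a power.

Several tools are borrowed. We use the probabilistic form of the flow from [BBD], and norms in the spirit of [BS]. Truncating a flow and estimating the remainder stochastically is an idea from [Du, GM]. The sign behind our energy estimate is the repulsivity also exploited in [SSZZ]. We do not claim the finite size criterion of Appendix B as new: we recall doubling arguments of this kind from recent work on two-dimensional mass gaps, such as [O], and we include a proof.

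**Structure of the paper.** Section 2 constructs the formal expansion, and Section 3 compares it with the model. Section 4 proves the uniform estimates. Sections 5 and 6 prove the theorems.

**Notations.** Constants in $\lesssim$ never depend on $N$, the torus, or the parameters $\rho,m,t,\tau$. We write $\theta_x$ for translation and $\nabla$ for lattice differences. For deterministic $Y$, the notation $X\prec Y$, or $X=O_\prec(Y)$, means $\|X\|_{L^p}\lesssim N^\varepsilon Y$ for all $p<\infty$ and $\varepsilon>0$. We use two consequences freely.

- If $X_x\prec Y$ uniformly in $x$ and $\ell\le N^K$, then $\sup_x(1+|x|/\ell)^{-k}|X_x|\prec Y$ for any $k>0$.
- In a product whose factors are $\prec N^{O(1)}$, a factor $X\prec Y$ may be bounded by $N^\varepsilon Y$, at an additive cost $O_\prec(N^{-q})$ with $q$ arbitrary.

## 2. The renormalized $1/N$ expansion

### 2.1. Kernels and norms

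We use a mass $m\in[0,\sqrt{2\lambda}]$ and a condensate $t\in[0,2]$, with $mt=0$. Put $\delta=m+t$, $A_m=A+m^2$ and $T=t^{-2}\le\infty$. For $0\le\tau\le T$ define convolution kernels on $\mathbb Z^3$ by
$$
P_\tau=e^{-\tau A_m},\qquad \Gamma_\tau=t+\int_\tau^\infty P_s\,ds,\qquad \Pi_\tau(x)=2\int_0^\tau P_s(x)\Gamma_s(x)\,ds,
$$
and let $D_\tau$ be the operator $(\lambda^{-1}+\Pi_\tau)^{-1}$. The length scale at time $\tau$ is
$$\ell=\ell_\tau=\min\{\sqrt{1+\tau},\,1+1/\delta\}.$$
The measure $d\pi(s)=\ell_s^{-2}e^{-m^2s/2}ds$ satisfies, for $q>0$,
$$
\int_0^\tau\ell_s^{q}\,d\pi\lesssim\ell^q,\qquad\int_\tau^T\ell_s^{-q}\,d\pi\lesssim\ell^{-q},\qquad\int_0^\tau d\pi\lesssim\log(2\ell). \tag{2.1}
$$
For a scalar or vector valued function on $\mathbb Z^3$, put
$$|b|_{\tau,k}=\sup_{x,\,|\alpha|\le4}\ell^{|\alpha|}|\nabla^\alpha b(x)|(1+|x|/\ell)^{-k}.$$
The next lemma is proved in Appendix A.

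**Lemma 2.1.** *We have $D_\tau\gtrsim\ell^{-1}$ as an operator, and for all $\alpha,k$,*
$$
|\nabla^\alpha P_\tau(x)|\lesssim\frac{\ell^{-3-|\alpha|}e^{-m^2\tau/2}}{(1+|x|/\ell)^k},\qquad|\nabla^\alpha\Gamma_\tau|\lesssim\ell^{-1-|\alpha|},\qquad\sum_x(1+|x|/\ell)^k\Pi_\tau(x)\lesssim\ell,
$$
$$
|D_\tau b(0)|+\ell|\nabla D_\tau b(0)|\lesssim\ell^{-1}|b|_{\tau,k}.
$$
*For $\tau\le\delta^{-2}$, the difference between each kernel and its value at $m=t=0$ obeys the same upper bound with an extra factor $\delta\ell$.*

Throughout, $B$ is a symmetric function on $\mathbb Z^3\times\mathbb Z^3$. We write
$$B_d(x)=B(x,x),\qquad \sigma=\sigma_B=D_\tau B_d.$$
For a function $H$ of $n$ pairs $(x_i,y_i)$, define
$$
\|H\|_{\tau,k}=\sup\ \ell^{n+|\alpha|}\,|\nabla^\alpha H|\prod_{i=1}^n\Big(1+\frac{|x_i|+|y_i|}\ell\Big)^{-k},
$$
where $\nabla^\alpha$ has at most four differences in each of the $2n$ variables. We also use
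$$[B]_{\tau,k}=\ell^2\sup_x|\sigma_B(x)|(1+|x|/\ell)^{-k}\lesssim\ell|B_d|_{\tau,k}\lesssim\|B\|_{\tau,k}.$$

A *form of degree $n$* is a polynomial $u(B)=\langle u,B^{\otimes n}\rangle$. Its kernel is rapidly decreasing, symmetric within each pair, and symmetric under permutations of the pairs. We give the kernel the norm dual to $\|\cdot\|_{\tau,k}$. A bound on $\|u\|_\tau$ means a bound for every $k$, in which norms on the right side may carry a larger $k$.

Let $F'$ and $F''$ denote the kernels of the derivatives of a form $F$. For $Z=B$ or $Z(y,y')=\Gamma_\tau(y-y')$, set
$$
\{F,u\}_Z=\sum_{z,x,y,x',y'}F'_{xy}\,(u\circ\theta_z)'_{x'y'}\,P_\tau(x-x')Z(y,y'),
$$
$$
\Delta_ZF=\sum_{x,y,x',y'}F''_{xy,x'y'}\,P_\tau(x-x')Z(y,y').
$$

**Lemma 2.2.** *For both choices of $Z$,*
$$\|\{F,u\}_Z\|_\tau\lesssim\ell\,e^{-m^2\tau/2}\|F\|_\tau\|u\|_\tau,\qquad\|\Delta_ZF\|_\tau\lesssim\ell^{-2}e^{-m^2\tau/2}\|F\|_\tau.$$

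*Proof.* As a function of two pairs, $P_\tau(x-x')Z(y,y')$ has norm $\lesssim\ell^{-2}e^{-m^2\tau/2}\|Z\|$, and $\|\Gamma_\tau\|\lesssim1$. Our norms are suprema, so further variables can be carried along as parameters. This gives the second bound.

For the first, apply $u\circ\theta_z$ and then $F$. We have
$$1+|z|/\ell\le(1+|x|/\ell)(1+|x-x'|/\ell)(1+|x'-z|/\ell).$$
Hence the decay of $P_\tau$ yields any negative power of $1+|z|/\ell$, at the price of increasing $k$. This pays for recentering the weights, and the sum over $z$ costs $\ell^3$. $\square$

### 2.2. The linearized flow

The leading part of the effective potential will be
$$u_*(B)=\tfrac14B(0,0)\sigma_B(0),\qquad\|u_*\|_\tau\lesssim\ell^{-3}.$$
Regard $\sigma$ as a multiplication operator and put $\mathcal N_\tau B=P_\tau\sigma\Gamma_\tau+\Gamma_\tau\sigma P_\tau$. The derivative of $\sum_zu_*\circ\theta_z$ is the diagonal kernel $\sigma/2$, so
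$$
4\{F,u_*\}_\Gamma=F'[\mathcal N_\tau B]. \tag{2.2}
$$

For $s\le\tau$ define
$$
\mathcal T_{s,\tau}B=B-\int_s^\tau(P_r\sigma\Gamma_r+\Gamma_r\sigma P_r)\,dr,\qquad\sigma=D_\tau B_d. \tag{2.3}
$$
Its diagonal is $B_d-(\Pi_\tau-\Pi_s)\sigma=D_s^{-1}\sigma$. Hence $B_s=\mathcal T_{s,\tau}B$ solves $\partial_sB_s=\mathcal N_sB_s$, and $\sigma$ is conserved along this flow.

**Lemma 2.3.** *We have*
$$\|\mathcal T_{s,\tau}B\|_{s,k+3}\lesssim(\ell_s/\ell_\tau)^2\|B\|_{\tau,k}.$$
*If $\sigma_B(0)=0$, the factor $(\ell_s/\ell_\tau)^2$ can be replaced by $(\ell_s/\ell_\tau)^3\log(2\ell_\tau)$.*

*Proof.* Let $\|B\|_{\tau,k}=1$, $H=\mathcal T_{s,\tau}B$ and $\omega=1+(|x|+|y|)/\ell_s$. By Lemma 2.1, $|\sigma(z)|\lesssim\ell_\tau^{-2}(1+|z|/\ell_r)^k$ for $r\le\tau$. For a difference operator of total order $q\ge2$, (2.3) and (2.1) give
$$
|\nabla^qH|\lesssim\omega^k\Big(\ell_\tau^{-1-q}+\ell_\tau^{-2}\int_s^\tau\ell_r^{1-q}\,d\pi(r)\Big)\lesssim\omega^k\ell_s^{1-q}\ell_\tau^{-2}.
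$$
On the diagonal, $|H|=|(\lambda^{-1}+\Pi_s)\sigma|\lesssim\omega^k\ell_s\ell_\tau^{-2}$.

By symmetry, $H(x,x)+H(y,y)-2H(x,y)$ is a sum of $|x-y|_1^2$ mixed second differences. Therefore $|H|\lesssim\omega^{k+2}\ell_s\ell_\tau^{-2}$ everywhere. First differences follow by interpolation over a distance $\ell_s$. This proves the first claim.

If $\sigma(0)=0$, the gradient bound in Lemma 2.1 gives $|\sigma(z)|\lesssim\ell_r\ell_\tau^{-3}(1+|z|/\ell_r)^{k+1}$. The same computation applies, and the logarithm arises when $q=2$. $\square$

Applying the lemma to one pair at a time shows that, for a form of degree $n$,
$$\|u\circ\mathcal T_{s,\tau}\|_\tau\lesssim(\ell_s/\ell_\tau)^{2n}\|u\|_s. \tag{2.4}$$

### 2.3. Construction of the series

We look for $u=u_*+v$, where $v=\sum_{j,n}N^{-j}v_{j,n}$ and $v_{j,n}$ is a form of degree $n$, such that
$$
\partial_\tau v+v'[\mathcal N_\tau B]=-2\{v,v\}_\Gamma-2\{u,u\}_B+\frac2N(\Delta_\Gamma+\Delta_B)u. \tag{2.5}
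$$
In Section 3 this is identified with Polchinski's equation. We call $n+2j$ the *weight* of the term $(j,n)$.

**Proposition 2.4.** *There are numbers $\rho_j(m,t)$, $j\ge1$, such that the formal solution of (2.5) with initial value $-\frac12\sum_j\rho_j(m,t)N^{-j}\sigma(0)$ has $v_{0,n}=0$ for $n\le2$ and the following properties, for all $\varepsilon>0$ and $k$.*

1. *$\|v_{j,n}\|_\tau\lesssim\ell^{-3+\varepsilon}$ for $n\ge1$.*
2. *The multilinear forms at order $j=0$ satisfy*
$$|v_{0,n}(B_1,\dots,B_n)|\lesssim\ell^{-3}\sum_{i<i'}[B_i]_{\tau,k}[B_{i'}]_{\tau,k}\prod_{l\ne i,i'}\|B_l\|_{\tau,k}.$$
3. *$\rho_j(m,t)$ is continuous. With $\rho_j:=\rho_j(0,0)$, we have $|\rho_j(m,t)-\rho_j|\lesssim\delta^{1-\varepsilon}$.*

*Proof.* (1) Let $\zeta_{j,n}$ be the $(j,n)$ component of the right side of (2.5). Nonconstant terms of $v$ have weight at least three. Thus $\zeta_{j,n}$ involves only terms of lower weight and the term $(j-1,n+2)$. We induct on the weight, and at fixed weight on $j$. Lemma 2.2 gives
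$$\|\zeta_{j,n}(s)\|_s\,ds\lesssim\ell_s^{-3+\varepsilon}d\pi(s).$$

For $n\ne1$ the solution is
$$v_{j,n}(\tau)=\int_0^\tau\zeta_{j,n}(s)\circ\mathcal T_{s,\tau}\,ds.$$
If $n\ge2$, then $2n>3$, and (2.4) and (2.1) prove the bound.

For $n=1$ we use the translation invariant trajectory
$$
b_s(x,y)=\lambda^{-1}+\sum_z\Pi_s(z)+2\int_s^T\big[(P_r*\Gamma_r)(0)-(P_r*\Gamma_r)(x-y)\big]dr.
$$
It has $\sigma\equiv1$ and $\mathcal T_{s,\tau}b_\tau=b_s$. As in Lemma 2.3, $\|b_s\|_{s,2}\lesssim\ell_s^2$. Put $c_j(s)=\zeta_{j,1}(s)(b_s)$, so that $|c_j(s)|\,ds\lesssim\ell_s^{-1+\varepsilon}d\pi$, and define
$$\rho_j(m,t)=2\int_0^Tc_j(s)\,ds.$$
The solution with this initial value is
$$
v_{j,1}(\tau)(B)=-\sigma(0)\int_\tau^Tc_j(s)\,ds+\int_0^\tau\zeta_{j,1}(s)\big(\mathcal T_{s,\tau}(B-\sigma(0)b_\tau)\big)ds. \tag{2.6}
$$
The first term has norm $\lesssim\ell^{-2}\ell^{-1+\varepsilon}$. The second claim of Lemma 2.3 bounds the other term by $\ell^{-3+\varepsilon}\log(2\ell)$. Since $\varepsilon$ is arbitrary, (1) follows.

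(2) The bound holds for $u_*$, because $B_d=D_\tau^{-1}\sigma$. At order $j=0$ the source consists of brackets only, and each of the two forms in a bracket has one contracted argument. By induction, each therefore contributes at least one factor $[B_i]$ from an uncontracted argument. Since $\sigma$ is conserved,
$$[\mathcal T_{s,\tau}B]_{s,k}\le(\ell_s/\ell_\tau)^2[B]_{\tau,k}.$$
Integration in $s$ now proceeds as in (1), without the loss $\ell^\varepsilon$.

(3) Continuity follows by dominated convergence in the finitely many sums and integrals that define $\rho_j(m,t)$.

Fix $\vartheta<1$, and subtract the construction at $m=t=0$ for times $\tau\le\delta^{-2}$. By Lemma 2.1, each kernel difference gains a factor $(\delta\ell_\tau)^\vartheta$. So do the differences of $\mathcal T_{s,\tau}$ and $b_\tau$, by the computation in Lemma 2.3. All our expressions are multilinear in these objects, so the induction gives (1) for differences with the extra factor $(\delta\ell)^\vartheta$.

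The only remaining integral over later times is $\int_\tau^Tc_j$. For $\vartheta+\varepsilon<1$, its difference is at most a constant times
$$\int_\tau^{\delta^{-2}}\ell_s^{-1+\varepsilon}(\delta\ell_s)^\vartheta d\pi+\delta^{1-\varepsilon}\lesssim\ell^{-1+\varepsilon}(\delta\ell)^\vartheta.$$
This closes the induction, and $\tau=0$ gives (3). $\square$

Observables are transported by the linearization of the flow:
$$
\partial_\tau F+F'[\mathcal N_\tau B]=-4\{F,v\}_\Gamma-4\{F,u\}_B+\frac2N(\Delta_\Gamma+\Delta_B)F. \tag{2.7}
$$

**Proposition 2.5.** *Let $m=t=0$. Start (2.7) at time $\tau_0$ from a form of degree $n_0\ge1$ with $\|F\|_{\tau_0}\lesssim1$. The formal solution $\sum N^{-j}F_{j,n}$ has only terms of weight at least $n_0$, and*
$$
\|F_{j,n}\|_\tau\lesssim(\ell_{\tau_0}/\ell)^2\ell^\varepsilon\quad(n\ge1),
$$
$$
|F_{j,0}(\tau)-F_{j,0}(\infty)|\lesssim(\ell_{\tau_0}/\ell)^2\ell^\varepsilon,\qquad|F_{j,0}(\infty)|\lesssim\ell_{\tau_0}^\varepsilon .
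$$

*Proof.* Use the same order of induction. By Lemma 2.2 the sources are bounded by $(\ell_{\tau_0}/\ell_s)^2\ell_s^\varepsilon\,d\pi(s)$. For $n\ge1$, apply (2.4) and (2.1). For $n=0$, integrate directly. $\square$

## 3. Comparison with the effective potential

In Section 4 we choose a small absolute constant $b>0$. Set
$$\nu=N^{-b},\qquad a=b/48.$$
From now on $u$ and $v$ are truncated at weight $n_*$. We put
$$
\rho(m,t)=\Gamma_0(0)-\frac{m^2}\lambda+\sum_{2j+1\le n_*}\rho_j(m,t)N^{-j}. \tag{3.1}
$$

Fix $K$. In Sections 3 and 4 we consider times $\tau\le\bar\tau\le T$ and assume
$$
\ell_{\bar\tau}\le N^K,\qquad t\,\ell_{\bar\tau}\le\nu,\qquad|\rho-\rho(m,t)|\le N^{-an_*},\qquad\text{all sides of }\Lambda\text{ are at least }N\ell_{\bar\tau}. \tag{3.2}
$$
There is no upper bound on the size of $\Lambda$. Functions on $\Lambda$ are extended periodically to $\mathbb Z^3$. We call a quantity *negligible* if, for any given $q$, it is $\prec N^{-q}$ once $n_*$ is large enough.

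### 3.1. The exact flow

Let
$$V_0=N\sum_{x\in\Lambda}\Big[\frac\lambda4(Q(x,x)-\rho)^2-\frac{m^2}2Q(x,x)\Big].$$
Define $e^{-V_\tau}$ as the convolution of $e^{-V_0}$ with the Gaussian measure of covariance $C_\tau=\int_0^\tau P_s\,ds$. With $\partial$ denoting the gradient in the field, Polchinski's equation is
$$\partial_\tau V=\tfrac12\mathrm{Tr}(P_\tau\partial^2V)-\tfrac12\langle\partial V,P_\tau\partial V\rangle.$$

Let $d\Psi_\tau=-A_m\Psi_\tau d\tau+P_\tau^{1/2}dW_\tau$ with $\Psi_0=\Phi\sim\mu_\Lambda$. Then $\Psi_{\tau+h}$ equals $P_h\Psi_\tau$ plus an independent Gaussian field of covariance $P_{\tau+h}C_h$. Completing the square shows that $\Psi_\tau$ has density proportional to
$$\exp\big(-\tfrac12\langle\Psi,A_mP_\tau^{-1}\Psi\rangle-V_\tau(\Psi)\big). \tag{3.3}$$
It also shows that, given $\Psi_\tau$, the law of $\Psi_s$ for $s<\tau$ is the Gaussian with mean $\Psi_\tau$ and covariance $C_\tau-C_s$, tilted by $e^{-V_s}$. Differentiating in $s$ gives, for smooth $F_s$ of polynomial growth,
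$$
F_\tau(\Psi_\tau)=\mathbf E\Big[F_0(\Psi_0)+\int_0^\tau(\partial_s-\mathscr L_s)F_s(\Psi_s)\,ds\,\Big|\,\Psi_\tau\Big], \tag{3.4}
$$
where $\mathscr L_s=\tfrac12\mathrm{Tr}(P_s\partial^2)-\langle P_s\partial V_s,\partial\rangle$. In particular,
$$\partial V_\tau(\Psi_\tau)=\mathbf E[\partial V_0(\Phi)\mid\Psi_\tau].$$

The quantities we must control are
$$
B_\tau(x,y)=\frac{\Psi_\tau(x)\cdot\Psi_\tau(y)}N-\Gamma_\tau(x-y),\qquad X_\tau=\|B_\tau\|_{\tau,1}.
$$
All translates $\theta_xB_\tau$ have the same law.

**Lemma 3.1.** *We have $|\nabla^\alpha\Psi_\tau(x)|\prec\sqrt N\ell^{-|\alpha|}$ for all $\alpha$, and $|\partial_xV_\tau(\Psi_\tau)|\prec\sqrt N$. For $\tau\le\tau'\le\bar\tau$,*
$$
X_\tau\prec N^{-2a}\quad\Longrightarrow\quad X_{\tau'}\prec(\ell_{\tau'}/\ell_\tau)^{10}N^{-2a}. \tag{3.5}
$$

*Proof.* Put $q=Q(x,x)$ and integrate by parts in (1.1) with the vector field $q^p\Phi(x)$ at the site $x$. By Hölder's inequality and translation invariance, $\mathbf E[q^p\,\Phi(x)\cdot A\Phi(x)]\ge0$. Hence
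$$\lambda\,\mathbf E[q^{p+1}(q-\rho)]\le(1+2p)\,\mathbf Eq^p,$$
so all moments of $q$ are bounded. The first two claims follow.

For (3.5), let $h=\tau'-\tau$ and note that $P_h\Gamma_\tau P_h+P_{\tau'}C_h=\Gamma_{\tau'}$. Thus $B_{\tau'}$ is the sum of four terms:

- $P_hB_\tau P_h$;
- the cross terms between $P_h\Psi_\tau$ and the noise;
- the centered square of the noise;
- the difference between the periodized kernel $P_{\tau'}C_h$ and the kernel itself.

Changing the scale in the norm costs at most $(\ell_{\tau'}/\ell_\tau)^{10}$. The second and third terms are averages of $N$ conditionally independent centered variables, and gain $N^{-1/2}$.

The last term has norm $O(1/N)$. Indeed, it is smaller than any power of $1/N$ unless $|x-y|\ge N\ell_{\tau'}/2$, and there the weight supplies a factor $1/N$. $\square$

### 3.2. The approximate flow

Define
$$V^{\rm ap}_\tau(\Psi)=N\sum_{x\in\Lambda}u_\tau(\theta_xB),\qquad B=\Psi\cdot\Psi/N-\Gamma_\tau.$$
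If $\rho=\rho(m,t)$, then (3.1) shows that $V_0-V_0^{\rm ap}$ is $|\Lambda|$ times a constant.

For functions $F,U$ of $Q=\Psi\cdot\Psi/N$, the chain rule gives
$$
\tfrac12\mathrm{Tr}(P\partial^2F)=F'[P]+\tfrac2N\Delta_QF,\qquad \langle\partial F,P\,\partial(NU)\rangle=4\sum F'_{xy}U'_{x'y'}P_{xx'}Q_{yy'}. \tag{3.6}
$$
The term $F'[P]$ is cancelled by $\partial_\tau B=P_\tau$. Polchinski's equation therefore becomes, after summation over translates,
$$\partial_\tau u=-2\{u,u\}_{\Gamma+B}+\tfrac2N\Delta_{\Gamma+B}u.$$
Since $\partial_\tau D_\tau=-D_\tau(\partial_\tau\Pi_\tau)D_\tau$, the translates of $\partial_\tau u_*+2\{u_*,u_*\}_\Gamma$ sum to zero. By (2.2), what remains is (2.5).

On the torus, $P$ in (3.6) is periodized. In the second formula, unfolding the sum over translates removes the periodization exactly. In the first, removing it changes the $\|\cdot\|_{\tau,k}$ norm by a relative amount $O(N^{-k})$, and $k$ is arbitrary. Consequently the residual
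$$\mathcal R=\partial_\tau V^{\rm ap}-\tfrac12\mathrm{Tr}(P\partial^2V^{\rm ap})+\tfrac12\langle\partial V^{\rm ap},P\partial V^{\rm ap}\rangle$$
equals $N\sum_xr(\theta_xB)$, where $r$ is a finite sum of forms with norms $\lesssim N^{-j}\ell^{-5+\varepsilon}e^{-m^2\tau/2}$ and degrees $n>n_*-2j$.

Put $E=V-V^{\rm ap}$ and $e=\partial E$. Subtracting the two equations, and then differentiating, gives
$$
(\partial_\tau-\mathscr L)E=\tfrac12\langle e,Pe\rangle-\mathcal R,\qquad(\partial_\tau-\mathscr L)e=-(\partial^2V^{\rm ap})Pe-\partial\mathcal R. \tag{3.7}
$$
For a scalar function $g$, write $e(g)=\sum_xg(x)e(x)\in\mathbb R^N$ and $|||g|||_\tau=\sum_x|\theta_xg|_{\tau,5}$.

**Lemma 3.2.** *Suppose that $\tau=0$, or that $X_s\prec N^{-a}$ for all $s\le\tau$. Then $e_\tau(g)$, evaluated at $\Psi_\tau$, is negligible uniformly in $|||g|||_\tau\le1$.*

*Proof.* Fix $p$ and let $\epsilon_s=\sup\{\|e_s(g)\|_{L^p}:|||g|||_s\le1\}$. The norm $|||g|||_s$ increases with $s$. The Sobolev inequality on cubes of side $\ell_s$, together with Lemma 2.1, gives
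$$\big\|\,|\theta_xP_se_s|_{s,5}\big\|_{L^p}\lesssim e^{-m^2s/2}\epsilon_s,$$
with a constant independent of $p$.

Consider the term with index $x$ in $\partial^2V_s^{\rm ap}(h,h')$. On the event $\|\theta_xB_s\|_{s,1}\le N^{-a/2}$, it is at most
$$c_1\ell_s^{-2}\,|\theta_xh|_{s,5}\,|\theta_xh'|_{s,5}.$$
For large $N$, the constant $c_1$ does not depend on $n_*$. Indeed, $u_*$ obeys this bound, while each term of $v$ has an extra factor $\ell_s^\varepsilon N^{-a/2}=o(1)$. By Lemma 3.1, the complementary event contributes less than any power of $1/N$.

The initial error and $\partial\mathcal R$ contribute $O(N^{1-an_*})$. Hence (3.4) and (3.7) give, for $s\le\tau$,
$$\epsilon_s\le O(N^{1-an_*})+c_2\int_0^s\epsilon_r\,d\pi(r).$$
By Gronwall's lemma and (2.1), $\epsilon_\tau\lesssim\ell^{c_3}N^{1-an_*}$, with $c_3$ independent of $p$ and $n_*$. Since $\ell\le N^K$, the claim follows. $\square$

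## 4. Uniform estimates from Dyson–Schwinger equations

**Proposition 4.1.** *Assume (3.2), with $n_*$ large. Suppose that either $\tau=0$, or else $\tau\ge1$, $\ell=\sqrt{1+\tau}$ and $X_s\prec N^{-a}$ for all $s\le\tau$. Then*
$$
X_\tau\prec N^{-2a},\qquad \ell^2\,\mathbf EB_\tau(0,0)^2\lesssim N^\varepsilon\nu^3 .
$$

*Proof.* We use units in which $\ell=1$. The lattice becomes $\ell^{-1}\mathbb Z^3$, and $\int$ denotes $\ell^{-3}\sum$. We multiply $\Psi$ by $\ell^{1/2}$, the quantities $B,\Gamma,D,m,t$ by $\ell$, and $A$ by $\ell^2$. Then $D\gtrsim1$, $m\lesssim1$, $t\le\nu$, and the torus has sides at least $N$.

We drop the index $\tau$ and write $(h\otimes h')(x,y)=h(x)\cdot h'(y)$. Put
$$Y_x=|\theta_xB_d|_{10},\qquad\|F\|_x=\|\theta_xF\|_{k},$$
with $k$ large and fixed. The symbol $\xi_x$ denotes nonnegative random variables with $\xi_x\prec1$. Finitely many errors of size $N^{-1/2}\nu^{-c}$ will occur, with absolute constants $c$. We choose $b$ so small that they are all at most $\nu^2$.

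**Step 1. The effective force.** Let $f=\partial V^{\rm ap}$. For a vector valued test function $h$,
$$\int f\cdot h=N\,\mathcal W[h\otimes\Psi/N],\qquad \mathcal W[F]:=2\int u'(\theta_xB)[\theta_xF]\,dx.$$

We use the weight
$$
w(x)=\langle x\rangle^{-1/2}(1+c^2\nu^2|x|^2)^{-4},\qquad\langle x\rangle=(\nu^{-1}+|x|^2)^{1/2},\qquad g=\sqrt w,
$$
and write $(wF)(x,y)=w(x)F(x,y)$. We have $|\nabla^\alpha w|\lesssim w\langle x\rangle^{-|\alpha|}$, and similarly for $g$. Also $w(y)\lesssim w(x)(1+|x-y|)^9$.

In the continuum, $-\Delta\langle x\rangle^{-1/2}\ge\frac14\langle x\rangle^{-5/2}$. The cutoff contributes $O(c^2\nu^2w)$ to $Aw$, and the lattice contributes $O(w\langle x\rangle^{-4})$. So for small $c$ and large $N$,
$$
Aw\ge\tfrac15\langle x\rangle^{-2}w-\nu^2w,\qquad w(0)=\nu^{1/4},\qquad\int w\asymp\nu^{-5/2},\qquad\int w\langle x\rangle^{-2}\lesssim\nu^{-1/2}. \tag{4.1}
$$

Proposition 2.4(1) and (2) give
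$$
|\mathcal W[F]|\le\int\xi_x(Y_x+N^{-1})\|F\|_x,\qquad\Big|\mathcal W[wB]-\int wB_d\,DB_d\Big|\le\int w\,\xi_x(N^{-a}Y_x^2+N^{-1}). \tag{4.2}
$$
These bounds also hold at $\tau=0$, where $X_0\prec1$ by Lemma 3.1 and $v$ is linear of size $O(1/N)$.

By Lemma 3.1, all derivatives of $B_d$ are $\prec N^K$. On a cube of side $N^{-\varepsilon}$, the function $B_d$ is therefore close to a polynomial of bounded degree, with an error smaller than any prescribed power of $1/N$. Equivalence of norms on polynomials gives, for every $\varepsilon>0$,
$$
Y_x^2\le N^\varepsilon\int(1+|x-y|)^{-20}B_d(y)^2\,dy+O_\prec(N^{-1}). \tag{4.3}
$$
If the lattice spacing is of order $N^{-\varepsilon}$ or larger, this is immediate.

**Step 2. Dyson–Schwinger equations.** Let
$$S=A_mP^{-1}\Psi+f+e$$
be the gradient of the action in (3.3). For scalar test functions $h_1,h_2$ on $\Lambda$, put
$$\beta=\langle h_1,h_2\rangle,\qquad Z=S(h_1)\cdot\Psi(h_2)/N-\beta.$$
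Integration by parts along the vector field $\chi=h_1\Psi(h_2)$ yields
$$
\mathbf EZ^{2p}=\frac{2p-1}N\,\mathbf E\Big[Z^{2p-2}\Big(\frac{\langle\chi,(\partial S)\chi\rangle}N+\beta(Z+\beta)\Big)\Big].
$$

For $\tau>0$, the Gaussian convolution gives $\partial^2V_\tau\le C_\tau^{-1}$, and so $\partial S\le(PC_\tau)^{-1}$. For $\tau=0$, the explicit Hessian and Lemma 3.1 apply. In either case, if $h_1$ is $Pg$ or a derivative of the kernel $H$ below, and $h_2$ is a derivative of a point mass, then
$$Z\prec N^{-1/2}\nu^{-c}. \tag{4.4}$$
Periodizing these test functions costs $O(N^{-1}\nu^{-c})$ in the weighted estimates below, as in Lemma 3.1.

Put
$$\hat\nu^2=(\nu^2-m^2)_+,\qquad J=(A_m+\hat\nu^2)^{-1},\qquad H=PJ.$$
Applying $H$ to $S$ gives
$$
\Psi=HS-Hf+\hat\nu^2J\Psi-He. \tag{4.5}
$$
Let $\tilde f=f-\hat\nu^2\Psi$ and $\widetilde{\mathcal W}[F]=\mathcal W[F]-\hat\nu^2\int F(x,x)$. The kernel $J-H=C_\tau(1-\hat\nu^2J)$ has bounded $L^1$ norm. By Lemma 3.2, therefore,
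$$\Psi=HS-H\tilde f+O_\prec(\nu^2\sqrt N),$$
and the same holds for derivatives up to order four.

Pair this identity with $w\tilde f/N$. By (4.4), we may replace $HS\otimes\Psi/N$ by $H$. With (4.2) we obtain
$$
\widetilde{\mathcal W}[wB]+\widetilde{\mathcal W}[w(\Gamma-H)]+\frac1N\int w\,\tilde f\cdot H\tilde f\ \le\ \nu^2\int w\,\xi_x(Y_x+\nu^2)\ \le\ \nu\int wY^2+O_\prec(\nu^{1/2}). \tag{4.6}
$$

**Step 3. Lower bounds on the three terms in (4.6).**

*First term.* By Lemma 2.1, $|[g,D]B_d|\lesssim\nu^{1/2}gY$. Together with $D\gtrsim1$ and (4.2), this gives
$$
\widetilde{\mathcal W}[wB]\ge c\int wB_d^2-N^{\varepsilon-a}\int wY^2-O_\prec(\nu^{1/2}). \tag{4.7}
$$

*Second term.* It vanishes if $m\ge\nu$, so assume $m<\nu$. The kernel
$$\Gamma-H=t+\int_0^\infty(1-e^{-s\hat\nu^2})P_{\tau+s}\,ds$$
is even. Its value $\kappa$ at the origin satisfies $0\le\kappa\lesssim\nu$, and its derivatives of order at least two are $O(\nu^2)$. Up to an error like the right side of (4.6), the second term is therefore $\kappa\,\mathcal W[w\otimes1]$.

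Put $\bar g=Pg$. Since
$$\tfrac12(w(x)+w(y))=g(x)g(y)+\tfrac12(g(x)-g(y))^2,$$
the symmetrization of $w\otimes1$ differs from $\bar g\otimes\bar g$ by $O\big(w(x)(\langle x\rangle^{-2}+\nu^2)\big)$ in the norm $\|\cdot\|_x$.

Now expand one factor in $|S(\bar g)|^2/N\ge0$ using the definition of $S$, and apply (4.4) to its products with the other factor. This gives
$$\mathcal W[\bar g\otimes\bar g]\ge-\langle g,A_mPg\rangle-O_\prec(1).$$
By (4.1), $\langle g,A_mPg\rangle\lesssim\nu^{-1/2}$. We conclude that
$$\kappa\,\mathcal W[w\otimes1]\ge-O_\prec(\nu^{1/2}). \tag{4.8}$$

*Third term.* Let $\psi=JP^{1/2}\tilde f$. Then
$$
\int w\tilde f\cdot H\tilde f=\int w\,\psi\cdot(A_m+\hat\nu^2)\psi+\int\tilde f\cdot[w,P^{1/2}]\psi .
$$
Summation by parts gives
$$\int w\,\psi\cdot A\psi=\int\bar w|\nabla\psi|^2+\tfrac12\int(Aw)|\psi|^2,$$
where $\bar w$ is the average of $w$ over an edge. Since $m^2+\hat\nu^2\ge\nu^2$, (4.1) shows that the first integral is at least $cNI$, where
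$$I=\frac1N\int w\big(|\nabla\psi|^2+\langle x\rangle^{-2}|\psi|^2\big).$$

To bound the commutator near $x$, split $\psi$ as $\psi(x)+(\psi-\psi(x))$. The kernel of $P^{1/2}$ is even, so the constant part sees only second derivatives of $w$. Thus
$$
\big|\theta_x[w,P^{1/2}]\psi\big|_{40}\lesssim\nu^{1/2}w(x)\Big(\frac{|\psi(x)|}{\langle x\rangle}+\int\frac{|\psi(y)-\psi(x)|}{(1+|x-y|)^{20}}\,dy\Big).
$$
Write $\psi(y)-\psi(x)$ as a sum of gradients, and use (4.2) and the Cauchy–Schwarz inequality. The commutator term, divided by $N$, is then at most
$$\nu^{1/2}I^{1/2}\Big(\int w\,\xi_x(Y_x+\nu^2)^2\Big)^{1/2}$$
in absolute value. Hence
$$
\frac1N\int w\,\tilde f\cdot H\tilde f\ge-N^\varepsilon\nu\int wY^2-O_\prec(\nu^{1/2}). \tag{4.9}
$$

**Step 4. The diagonal.** Insert (4.7)–(4.9) in (4.6). By (4.3), the terms containing $\int wY^2$ can be absorbed. We obtain
$$\int wB_d^2\prec\nu^{1/2}.$$
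Taking expectations and using translation invariance gives $\mathbf EB_d(0)^2\lesssim N^\varepsilon\nu^3$, which is the second claim. Since $w(0)=\nu^{1/4}$, (4.3) also gives
$$Y_x\prec\nu^{1/8},$$
first at $x=0$ and then everywhere by translation invariance.

**Step 5. Off the diagonal.** Use (4.5) again, now with $\nu$ replaced by $\nu_1=\nu^{1/24}=N^{-2a}$. By (4.2) and Step 4, $Hf/\sqrt N$ and its derivatives are $\prec\nu^{1/8}\nu_1^{-2}=\nu_1$. Multiplying (4.5) by $\Psi(y)/N$ and using (4.4), we find
$$B=H-\Gamma+\hat\nu_1^2\,(J\Psi)\otimes\Psi/N+O_\prec(\nu_1)$$
in the norm defining $X_\tau$.

All derivatives of $H-\Gamma$ of positive order are $O(\nu_1)$. Also $\hat\nu_1^2\|\nabla J\|_{L^1}\lesssim\nu_1$, and $|\nabla^\alpha\Psi|\prec\sqrt N$ for $|\alpha|\le4$. So every derivative of $B$ that involves $x$ contributes $O_\prec(\nu_1)$ to $X_\tau$. By symmetry, the same holds for $y$.

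Finally, summing gradients from the diagonal gives $B(x,y)\prec\nu_1(1+|x-y|)$ for $|x-y|\le N/2$. At larger distances we use $B\prec1$. Hence $X_\tau\prec\nu_1$. $\square$

**Corollary 4.2.** *Under (3.2), with $n_*$ large, $X_\tau\prec N^{-a}$ for all $\tau\le\bar\tau$. In particular, the conclusion of Lemma 3.2 holds at all these times.*

*Proof.* Proposition 4.1 gives $X_0\prec N^{-2a}$. By (3.5), the bound $N^{-a}$ persists while $\ell$ grows by a factor $N^{a/10}$. Proposition 4.1 then restores $N^{-2a}$. At most $10K/a+1$ such steps are needed, a number independent of $N$. $\square$

## 5. Location of the phase transition

We prove Theorem 1.1 here, except for the formula for $\rho_1$, which is derived in Section 6. Sections 3 and 4 are used with $K+2$ in place of $K$.

We have $\Gamma_0(0)=\rho_0+t$ when $m=0$, and $\rho_0-\Gamma_0(0)\asymp m$ when $t=0$. By (3.1) and Proposition 2.4(3), for $m,t\ge N^{-K-1}$,
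$$
\rho(0,t)-\rho^{(K)}=(1+o(1))\,t+O(N^{-K-1}),\qquad|\rho(m,0)-\rho^{(K)}|\lesssim m. \tag{5.1}
$$

**The massive side.** Let $\rho\le\rho^{(K)}-N^{-K}$. Since $\rho(\sqrt{2\lambda},0)<0$, continuity and (5.1) provide $m\gtrsim\rho^{(K)}-\rho$ with $\rho=\rho(m,0)$. Take $\bar\tau=\infty$, and let $L$ be a power of two in $[N\ell_\infty,2N\ell_\infty]$. Let $\Lambda$ have sides in $\{L,2L\}$.

The volume of $\Lambda$ is polynomial in $N$. By (3.4), (3.7) and Corollary 4.2, the quantity $\mathbf E[E_\tau(\Psi_\tau)]-E_0$ is therefore negligible. This holds uniformly in $\tau$, because the integrand carries the factor $e^{-m^2\tau/2}$.

As $\tau\to\infty$, both $\Psi_\tau$ and $\Gamma_\tau$ tend to zero. Hence
$$V_\infty(0)=c_N|\Lambda|+o(1),$$
with $c_N$ independent of $\Lambda$. The partition function of (1.1) is
$$Z_\Lambda=e^{-V_\infty(0)}\det(A_m/2\pi)^{-N/2}.$$
Since $mL\ge N$, Poisson summation shows that the logarithm of the second factor is also proportional to $|\Lambda|$, up to $o(1)$. Therefore
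$$2\log Z(2L,2L,L)-\log Z(2L,2L,2L)=o(1).$$
Lemma B.1 now gives exponential decay with rate $1/L\gtrsim(\rho^{(K)}-\rho)/N$.

**The ordered side.** Let $\rho\ge\rho^{(K)}+N^{-K}$. By continuity and (5.1), $\rho=\rho(0,t)$ for some $t=(1+o(1))(\rho-\rho^{(K)})$.

When $m=0$, the definition of $\Psi_\tau$ gives, in any state,
$$
\mathbf EB_\tau(0,0)=\mathcal G(\sqrt\tau)-\mathcal C(\sqrt\tau)-t. \tag{5.2}
$$
By (1.2), this is at most $M^2-t$. If $t\le\nu/2$, choose $\tau=\bar\tau$ with $t\ell=\nu$. Proposition 4.1 is uniform in the torus, and so
$$|\mathbf EB_\tau(0,0)|\lesssim N^\varepsilon\nu^{3/2}/\ell=o(t).$$
Thus $M^2\ge(1-o(1))t$.

If $t>\nu/2$, we use the quantity
$$
\alpha_N=\lambda\big(G(0)-\rho\big)+\frac{2\lambda}NG(0). \tag{5.3}
$$
On a torus, $|\Lambda|\alpha_N$ is the expected second derivative of the action under a constant shift of one component. By integration by parts it equals the expected square of the first derivative, so $\alpha_N\ge0$. Then (1.2) gives
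$$M^2\ge G(0)-\rho_0\ge\rho-\rho_0-O(1/N)=(1-o(1))t.\qquad\square$$

## 6. The $1/N$ expansion at the critical point

Let $\rho(N)$ be critical, and take $m=t=0$. The condition on $\rho$ in (3.2) then holds for every $n_*$, once $N$ is large.

Let $F_\tau$ be the solution from Proposition 2.5, truncated at weight $n_*$, with $\ell_{\tau_0}\lesssim N^K$. By (3.6) and (2.7), the quantity $(\partial_\tau-\mathscr L)F_\tau(B_\tau)$ is the sum of $\langle Pe,\partial F_\tau\rangle$, terms of weight greater than $n_*$, and periodization errors. By Corollary 4.2, all of these are negligible up to the time $\bar\tau$ with $\ell_{\bar\tau}=N^{2K+2}$.

Apply (3.4) between $\tau_0$ and $\bar\tau$, and use Proposition 2.5 at time $\bar\tau$. This gives
$$
\mathbf E\,F_{\tau_0}(B_{\tau_0})=\sum_{n_0/2\le j\le K}N^{-j}F_{j,0}(\infty)+O(\ell_{\tau_0}^\varepsilon N^{-K-1}). \tag{6.1}
$$
The bound is uniform over large tori. By Lemma 3.1 it therefore holds in every state.

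**Proof of Theorem 1.2.** We have $Q=C+B_0$. Part (1) is (6.1) with $\tau_0=0$, applied to each monomial in $B_0$.

For (2), start from a monomial in the variables $\sigma(x)=\lambda B_0(x,x)$. The terms of lowest weight solve
$$\partial_\tau F+F'[\mathcal N_\tau B]=\tfrac2N\Delta_\Gamma F.$$
Since $\sigma$ is conserved by the linear flow, they are polynomials in $\sigma$. On such polynomials this is the heat equation with covariance rate
$$\tfrac2ND_\tau(\partial_\tau\Pi_\tau)D_\tau=-\tfrac2N\partial_\tau D_\tau.$$
We have $D_0=\lambda$, and the symbol of $D_\tau$ tends to $D$. By (6.1), the moments of $\sqrt N\lambda B_0(x,x)$ converge to those of the Gaussian field with spectral density
$$2(\lambda-D)=\frac{2\lambda^2\Pi}{1+\lambda\Pi}.\qquad\square$$

**Proof of Theorem 1.3 and of the formula for $\rho_1$.** The expansion and the bounds on $g_j$ follow from (5.2), (6.1) and Proposition 2.5, with $\tau_0=R^2$ and $F=\ell_{\tau_0}B(0,0)$. In particular, the limit
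$$h(\tau)=\lim_{N\to\infty}N\big(\mathcal G-\mathcal C\big)(\sqrt\tau)$$
exists and tends to zero as $\tau\to\infty$. It remains to compute $h$.

Two integrations by parts in (1.1) give
$$
A^2G=A\delta_0-\alpha_N\delta_0+U,\qquad U(x)=\lambda^2\,\mathbf E\big[(Q(0,0)-\rho)(Q(x,x)-\rho)\,Q(0,x)\big].
$$
Here $|U(x)|\le U(0)$. By (6.1) and Theorem 1.2(2), $NU$ converges pointwise and boundedly. The limit is the product of $C$ with the covariance whose spectral density is $2(\lambda-D)$. Its Fourier transform is
$$\gamma-\Sigma(p),\qquad\text{where}\quad\gamma=2\lambda\rho_0-2\int\frac DA\,dp.$$
By (5.3), $N\alpha_N$ converges to $\alpha=\lambda(h(0)-\rho_1)+2\lambda\rho_0$. Consequently
$$
h''(\tau)=4\int e^{-2\tau A(p)}\big(\gamma-\alpha-\Sigma(p)\big)\,dp. \tag{6.2}
$$

We next find the behavior of $\Sigma$ near zero. Since $1/A(q)=|q|^{-2}+O(1)$, we have $\Pi(q)=1/(8|q|)+O(1)$, and hence $D(q)=8|q|+O(|q|^2)$.

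In the integral defining $\Sigma(p)$, the region $|q|\le2|p|$ contributes $O(|p|^2)$. Outside it we expand in $p$. The odd terms vanish, and the fourth order remainder contributes $O(|p|^2)$. For the second order term we use cubic symmetry and $\Delta_q(1/A)=2|q|^{-4}+O(|q|^{-2})$. This gives
$$
\Sigma(p)=\frac{|p|^2}3\int_{2|p|<|q|<1}\frac{16}{|q|^3}\frac{d^3q}{(2\pi)^3}+O(|p|^2)=\frac8{3\pi^2}|p|^2\log\frac1{|p|}+O(|p|^2). \tag{6.3}
$$

In particular, $\tilde h(\tau)=-\int e^{-2\tau A}\,\Sigma A^{-2}\,dp$ is well defined and tends to zero. By (6.2),
$$(h-\tilde h)''=4(\gamma-\alpha)P_{2\tau}(0),$$
and $P_{2\tau}(0)\asymp\tau^{-3/2}$ for large $\tau$. Since $h-\tilde h$ tends to zero, we must have $\alpha=\gamma$ and $h=\tilde h$.

The identity $\alpha=\gamma$, together with $h(0)=-\int\Sigma A^{-2}\,dp$, is the formula for $\rho_1$. Finally, (6.3) gives
$$
g_1(R)=\frac{h(R^2)}{\mathcal C(R)}=-\frac8{3\pi^2}\log R+O(1).\qquad\square
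$$

## Appendix A. Proof of Lemma 2.1

The bound on $P_\tau$ is the usual lattice heat kernel estimate. When $\sqrt{1+\tau}>\ell$, half of the factor $e^{-m^2\tau}$ pays for replacing $\sqrt{1+\tau}$ by $\ell$. Integration in time gives the bounds on $\Gamma_\tau$ and $\Pi_\tau$.

Put $r=\min(\ell,1/|p|)$. The Fourier transform of $x^\alpha P_s(x)\Gamma_s(x)$ is
$$O\big(\ell_s^{|\alpha|-1}(1+\ell_s|p|)^{-2}e^{-m^2s/2}\big).$$
Hence $|\partial^\alpha\widehat\Pi_\tau(p)|\lesssim\ell^{|\alpha|}r$.

The transform of $P_s(x)\Gamma_s(x)$ is a convolution of nonnegative measures. If $r$ is large and $s\in[r^2/4,r^2/2]$, restricting this convolution to $|q|\le1/r$ shows that it is $\gtrsim1/r$. Integrating over these $s$, and using $\lambda^{-1}>0$ when $r$ is bounded, we obtain
$$\lambda^{-1}+\widehat\Pi_\tau(p)\asymp r.$$
Therefore $D_\tau\gtrsim1/\ell$ and $|\partial^\alpha\widehat D_\tau(p)|\lesssim\ell^{|\alpha|-1}(1+\ell|p|)$.

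Let $d=D_\tau(1+\ell^2A)^{-2}$. The symbols of $d$ and $\ell\nabla d$ are $O(\ell^{-1}(1+\ell|p|)^{-2})$, and each derivative costs a factor $\ell$. By the Cauchy–Schwarz inequality and Plancherel's theorem,
$$\sum_x(1+|x|/\ell)^k\big(|d|+\ell|\nabla d|\big)\lesssim\ell^{-1}.$$
Writing $D_\tau b=d*(1+\ell^2A)^2b$ gives the last bound of the lemma.

For the differences, let the superscript $0$ denote the value at $m=t=0$. We use $1-e^{-m^2s}\le m\sqrt s$ and the identity
$$D_\tau-D_\tau^0=-D_\tau(\Pi_\tau-\Pi^0_\tau)D^0_\tau.$$
For $\Gamma_\tau$ without derivatives we use
$$t+\int_0^\infty(1-e^{-m^2s})(1+s)^{-3/2}ds\lesssim\delta.$$
Each estimate above then gains a factor $\delta\ell$. $\square$

## Appendix B. A finite size criterion for the mass gap

Let $Z(L_1,L_2,L_3)$ be the partition function of (1.1), which is symmetric in its arguments. Put
$$d(L_1,L_2;L_3)=2\log Z(L_1,L_2,L_3)-\log Z(L_1,L_2,2L_3).$$

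**Lemma B.1.** *Suppose that $d(2L,2L;L)\le10^{-3}$ for some power of two $L\ge4$. Then in every state, for $F,F'$ as in Theorem 1.1,*
$$|\mathrm{Cov}(F,F')|\le\|F\|_\infty\|F'\|_\infty e^{-n/L}.$$

*Proof.* We have $Z=\sum_i\kappa_i^{L_3}$, where $\kappa_0\ge\kappa_1\ge\dots\ge0$ are the eigenvalues of the transfer operator. The probabilities $p_i=\kappa_i^{L_3}/Z$ satisfy $e^{-d}=\sum p_i^2\le p_0$. So $d\ge0$, and when $d\le1/10$,
$$
\sum_{i\ge1}(\kappa_i/\kappa_0)^{L_3}\le e^d-1,\qquad d(L_1,L_2;2L_3)\le2(e^d-1)^2\le3d^2. \tag{B.1}
$$

The symmetry of $Z$ gives the identity
$$
d(2L_1,L_2;L_3)=2d(L_1,L_2;L_3)-2d(L_2,L_3;L_1)+d(L_2,2L_3;L_1).
$$
Take $L_1=2L$ and $L_3=L$, and bound the last term by (B.1). We get
$$d(4L,L_2;L)\le3\,d(2L,L_2;L)$$
whenever $d(2L,L_2;L)\le1/10$. Applying this twice, and then (B.1), yields
$$d(4L,4L;2L)\le243\,d(2L,2L;L)^2.$$

By iteration, $243\,d(2L_k,2L_k;L_k)\le e^{-2^k}$ for $L_k=2^kL$. On the cubic torus of side $2L_k$, (B.1) then gives
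$$\sum_{i\ge1}(\kappa_i/\kappa_0)^{L_k}\le e^{-2^k}.$$
Thus $\kappa_1/\kappa_0\le e^{-1/L}$. Moreover, the $L_k$-th power of the normalized transfer operator differs from the projection on its top eigenvector by $o(1)$ in trace norm.

Inserting a bounded observable in the transfer formula gives an operator of norm at most its supremum. The covariance bound follows as $k\to\infty$. $\square$
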